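\documentclass{amsart}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\hX}{\widehat{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Min}{Min}

\begin{document}

\title[Torsion homology and systoles of orbifolds]{Bounds on torsion homology and systoles of negatively curved orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Torsion homology, lattices, orbifolds, Margulis lemma, systole length}

\subjclass[2020]{Primary 22E40, 53C20; Secondary 20J06, 57R18}

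\begin{abstract}
Let $\Gamma$ be a lattice of isometries of a simply connected manifold of pinched negative curvature and dimension at least four. We bound the logarithm of the order of the torsion subgroup of $H_k(\Gamma;\Z)$ by a constant times the covolume of $\Gamma$. The constant depends only on $k$, the dimension and the pinching, so $\Gamma$ may have finite subgroups of any size. This answers a question of Bader, Gelander and Sauer about lattices in Lie groups of rank one. We show that the dependence on the pinching is necessary, although for torsion-free lattices it is not. We also bound the number of unit balls needed to cover the very thin part of the quotient orbifold away from its cusps, and deduce a lower bound on its systole length.
\end{abstract}

\maketitle

\section{Introduction}
A recurring problem in negative curvature is to bound the topology of a space in terms of its volume. For the homology of manifolds this problem is well understood. Less is known for orbifolds, or equivalently for lattices with elements of finite order.

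Gromov \cite{BGS85} proved that the Betti numbers of a complete manifold with sectional curvature in $[-1,0)$ are at most a dimensional constant times its volume. Gelander \cite{Gel04} conjectured that locally symmetric manifolds, apart from non-arithmetic ones of dimension three, have simplicial models of bounded degree whose size is linear in the volume. He proved this for non-compact arithmetic manifolds, and Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved it for all arithmetic manifolds. Such a model bounds the logarithm of the order of the torsion in homology linearly in the volume. Bader, Gelander and Sauer \cite{BGS20} obtained this torsion bound for all manifolds of dimension other than three whose curvature lies in a closed subinterval of $[-1,0)$. Their constant depends only on the dimension. In dimension three the bound fails because of Dehn filling.

Some of these results have been extended to lattices with torsion. Samet \cite{Sam13} bounded their rational Betti numbers and Gelander \cite{Gel11} bounded the number of generators of a lattice in a semisimple Lie group. Senska \cite{Sen} bounded the torsion homology of hyperbolic orbifolds, with constants that depend on further data such as the orders of the finite subgroups. Bader, Gelander and Sauer ask in Section 1.6 of \cite{BGS20} whether their own bound for lattices in rank one Lie groups holds without the assumption that the lattice is torsion-free. The difficulty is that the singular locus may have very large isotropy groups. Its neighbourhood is then very thin, and unlike a Margulis tube it can carry a complicated fundamental group.

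This article answers their question. By a \emph{lattice} we mean a discrete group of isometries with finite covolume whose finite subgroups have bounded order. This last condition is only qualitative and the bound enters none of our estimates. It is automatic for cocompact groups. It is also automatic for rank one symmetric spaces, by \cite{GR70} and Selberg's lemma.

\begin{theorem}\label{mainthm1}
Let $n\geq 4$, $k\geq 0$ and $0<a\leq 1$. There is a constant $C=C(n,a,k)$ with the following property. Let $X$ be a complete simply connected Riemannian $n$-manifold with sectional curvature in $[-1,-a^2]$ and let $\Gamma$ be a lattice of isometries of $X$. Then $H_k(\Gamma;\Z)$ is generated by at most $C\vol(X/\Gamma)$ elements, and
$$\log|\tors H_k(\Gamma;\Z)|\leq C\vol(X/\Gamma).$$
\end{theorem}

In particular the Betti numbers of $\Gamma$ over every field are linearly bounded in each degree. For Lie groups we obtain the following.

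\begin{theorem}\label{mainthm2}
Let $G$ be a connected simple Lie group of real rank one with finite centre, not locally isomorphic to $SO(2,1)$ or $SO(3,1)$. For every $k$ there is a constant $C=C(G,k)$ such that every lattice $\Gamma<G$ satisfies
$$\log|\tors H_k(\Gamma;\Z)|\leq C\vol(G/\Gamma).$$
\end{theorem}

\begin{remark}
The torsion-free statement in \cite{BGS20} allows $SO(2,1)$ and has a constant independent of $k$. Both features are lost once torsion is allowed. The $(m,m,m)$ triangle groups have coarea less than $2\pi$ and first homology $(\Z/m)^2$. And if a lattice contains $(\Z/2)^2$, as does the rotation subgroup of the reflection group of the right-angled $120$-cell, then $\dim H^k(\Gamma;\Z/2)$ is unbounded in $k$ by Quillen's theorem \cite{Qui71}, while its rational homology vanishes in large degrees.
\end{remark}

Our strategy has a loose parallel in the work of Kalelkar and Raghunath \cite{KR} on Pachner moves between geometric triangulations. They let a geometric quantity, the length of an edge on a cusp torus, deteriorate by a bounded factor at each step from one cell to the next. They then count the cells of a common subdivision by packing disjoint balls of definite volume, and finally cone off the cells one at a time. Our proof has three similar steps, with the displacement of an isometry on a frame bundle in place of the length of an edge. The first step loses a factor that is exponential in the depth inside the thin part. We can afford this for two reasons. In Section 2 we show that deep cells are exponentially rare. In Section 3 we show that the cost of a cell in the logarithm of the torsion is only polynomial in its depth.

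Two more direct approaches do not give a linear bound. One could pass to a torsion-free subgroup, but its index is at least the order of any finite subgroup. One could also cover the orbifold by small balls and assign to each ball the subgroup of $\Gamma$ generated by its short loops. But near a singular locus of order $m$ this subgroup is $\Z/m$ even at small depth, so each of the many shallow balls would cost $\log m$. We instead use groups that remember only the relations visible inside the ball.

In contrast with the result of \cite{BGS20} for manifolds, the constant in Theorem \ref{mainthm1} has to depend on the pinching.

\begin{theorem}\label{mainthm3}
For every $n\geq 4$ there are simply connected complete $n$-manifolds $X_m$ with sectional curvature in $[-1,0)$ and cocompact lattices $\Gamma_m$ of isometries of $X_m$, defined for all large $m$, such that $\vol(X_m/\Gamma_m)$ is bounded and $|\tors H_1(\Gamma_m;\Z)|\geq m$.
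\end{theorem}

We state separately the geometric estimate behind Theorem \ref{mainthm1}. Let $Z\subset X$ be the set of points that every parabolic element of $\Gamma$ moves by at least the Margulis constant, so that $Z/\Gamma$ is the orbifold with its cusps removed. Let $\nu(x)$ be the number of elements of $\Gamma$ that move $x$ by at most $1$. A set is \emph{$s$-separated} if its points are at distance at least $s$ from each other.

\begin{theorem}\label{mainthm4}
Let $X$ and $\Gamma$ be as in Theorem \ref{mainthm1} and let $V=\vol(X/\Gamma)$. There are constants $C,c>0$, depending only on $n$ and $a$, such that for all $t\geq 1$ a $1$-separated subset of $Z/\Gamma$ has at most $Ct^{-c}V$ points with $\nu\geq t$. Moreover, every loxodromic element of $\Gamma$ has translation length at least $c(1+V)^{-C}$ and every elliptic element has order at most $C(1+V)^C$.
\end{theorem}

For locally symmetric manifolds, polynomial bounds on the systole length go back to \cite{BS87} and \cite{Rez95}. We have not tried to optimise the exponents.

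\section{Systoles and a cover with boundedly many balls}
Our main tool in this section is the Margulis lemma. We fix $n$, $a$, $k$, $X$ and $\Gamma$ as in Theorem \ref{mainthm1}. The letters $C$ and $c$ stand for positive constants that depend only on $n$, $a$ and $k$, and may change from line to line. A quantity is \emph{bounded} if it is at most such a constant. We use the following standard facts. The first is in Section 9 of \cite{BGS85} and the others are in \cite{Bow95}, where it is shown that lattices in our sense are geometrically finite.

\begin{theorem}\label{known}
There are constants $\epsilon_0>0$ and $j_0\geq 1$, depending only on $n$, for which the following hold.
\begin{enumerate}
\item For each $x\in X$, the elements $g\in\Gamma$ with $d(x,gx)\leq\epsilon_0$ generate a group with a nilpotent subgroup of index at most $j_0$.
\item A virtually nilpotent subgroup of $\Gamma$ fixes a point of $X$, or preserves a geodesic, or contains a parabolic element and fixes the fixed point of that element at infinity.
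\item The stabiliser in $\Gamma$ of a parabolic fixed point $\xi$ preserves each horosphere centred at $\xi$ and acts cocompactly on it. For any $\Gamma$-invariant choice of open horoballs at the parabolic fixed points, $\Gamma$ acts cocompactly on the complement of their union.
\end{enumerate}
\end{theorem}

We also need one comparison estimate. Let $Y\subset X$ be a point or a complete totally geodesic submanifold. Consider a variation through geodesics that leave $Y$ orthogonally, and let $J(t)$ be the component of its Jacobi field normal to the geodesic, at distance $t$ from $Y$. Then $|J|$ is non-decreasing and $|J|''\geq a^2|J|$, so
\begin{equation}\label{jacobi}
|J(t)|\leq |J(t+s)|/\cosh(as)\qquad\text{for } s,t\geq 0.
\end{equation}

The section is organised as follows. In the first part we lift the action of $\Gamma$ to a bundle of frames, as is usual in the theory of collapsing \cite{CFG92}. Displacements there change by a bounded factor per unit distance (Lemma \ref{bundle}). Away from the cusps, the elements with small displacement commute and have only boundedly many axes and fixed sets (Lemma \ref{small}). In the second part we show that the level sets of the distance to such an axis or fixed set do not collapse to a point (Lemma \ref{crosssection}). This is where we use $n\geq4$. It follows that separated sets on these level sets double in size at regular intervals as we move outwards, which gives the count of deep points (Theorem \ref{mainsubthm}) and the bound on the systole. In the third part we construct the examples of Theorem \ref{mainthm3}.

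\subsection{Small isometries}

\begin{definition}
Let $N=n+k+2$. Let $\hX$ be the set of pairs $(x,u)$, where $x\in X$ and $u:T_xX\to\R^N$ is a linear isometric embedding. This is a bundle over $X$ whose fibre is a $(k+1)$-connected Stiefel manifold. We give it the Riemannian metric in which the fibres carry their standard metric, the horizontal spaces of the Levi-Civita connection are orthogonal to the fibres, and the projection is a Riemannian submersion. The group $\Gamma$ acts freely and isometrically by $g(x,u)=(gx,u\circ dg^{-1})$.

The group $O(N)$ acts isometrically on $\hX$, commutes with $\Gamma$ and is transitive on each fibre. So the distance from $(x,u)$ to $g(x,u)$ depends only on $x$ and $g$. We denote it by $|g|_x$. Note that $d(x,gx)\leq|g|_x$.

If $Y$ is a point or a geodesic, we trivialise $TX$ along $Y$ by parallel transport. An isometry $g$ that preserves $Y$ then has a rotational part $\rot(g)\in O(n)$. The map $\rot$ is a homomorphism, and $g$ is determined by $\rot(g)$ and its action on $Y$.
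\end{definition}

\begin{lemma}\label{bundle}
There is a bounded constant $\kappa\geq 1$ such that the following hold.
\begin{enumerate}
\item $|g|_y\leq e^{\kappa d(x,y)}|g|_x$ for all $x,y\in X$ and $g\in\Gamma$.
\item If $g$ preserves a point or geodesic $Y$, then $\|\rot(g)-I\|\leq\kappa|g|_x$ in the operator norm for all $x\in X$. If $x\in Y$, then also $|g|_x\leq d(x,gx)+\kappa\|\rot(g)-I\|$.
\item For $0<s\leq t\leq R$, an $s$-separated subset of a ball of radius $t$ in $X$ or $\hX$ has at most $C_R(t/s)^{\dim\hX}$ points, where $C_R$ depends only on $R$, $n$ and $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The curvature tensor of $X$ is bounded, as its sectional curvatures are.

(1) For a unit vector $w\in\R^N$, consider the horizontal vector field on $\hX$ that lies over $u^*w$ at $(x,u)$. Its flow commutes with $\Gamma$ and transports $u$ in parallel along a geodesic. If $J$ and $U$ are the horizontal and vertical parts of a variation of flow lines, then $J'=U^*w$ and $|U'|\leq C|J|$. So the time $t$ map is $e^{Ct}$-Lipschitz. For a suitable $w$, the time $d(x,y)$ map takes a given point over $x$ to a point over $y$.

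(2) Let $\Pi:\hX\to\hX|_Y$ transport a frame at $x$ in parallel along the perpendicular from $x$ to $Y$. The derivative of $\Pi$ does not increase the length of the horizontal part of a tangent vector. It changes the vertical part by an integral of the curvature tensor, which is at most $C\int|J|$, where $J$ is the normal Jacobi field along the perpendicular. By (\ref{jacobi}) this integral is at most $C$ times the length of the tangent vector. Hence $\Pi$ takes a shortest path from $(x,u)$ to $g(x,u)$ to a path of length at most $C|g|_x$ in $\hX|_Y$. This space is the Riemannian product of $Y$ and the Stiefel manifold, and $\Pi$ commutes with $g$. So the Stiefel coordinates of the ends of the path are $u'$ and $u'\circ\rot(g)^{-1}$ for some $u'$, which gives the first inequality. For the second, move horizontally along $Y$ and then inside a fibre.

(3) Over a ball of radius $3R$, the exponential map and radial parallel transport identify $\hX$ with the product of a Euclidean ball and the Stiefel manifold. By the curvature bounds this identification is bi-Lipschitz, with a constant that depends only on $R$, $n$ and $k$.
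\end{proof}

We refer to part (3) as \emph{packing}. It also applies in quotients by discrete groups of isometries, since a separated subset of a ball lifts to a separated subset of a ball of the same radius. The next lemma is the classical argument of Frobenius.

\begin{lemma}\label{frobenius}
Let $E<\Gamma$ preserve a point or geodesic $Y$. The elements $g\in E$ with $\|\rot(g)-I\|\leq1/4$ act on $Y$ by translations and generate an abelian subgroup of bounded index in $E$.
\end{lemma}
\begin{proof}
These elements can not reverse $Y$. Let $g$ and $g_0$ be two of them and put $g_{j+1}=gg_jg^{-1}g_j^{-1}$. For $j\geq1$ the element $g_j$ lies in the finite group that fixes $Y$ pointwise, and $\|\rot(g_{j+1})-I\|\leq\frac12\|\rot(g_j)-I\|$. So $g_j=1$ for large $j$.

Suppose $g$ commutes with $g_{j+1}$, and let $P=\rot(g)$ and $Q=\rot(g_j)$. Then $P$ commutes with $QPQ^{-1}$, so the image under $Q$ of a complex eigenspace of $P$ is invariant under $P$. As $Q$ takes no unit vector to an orthogonal one, this image is the same eigenspace. Hence $P$ commutes with $Q$, and $g$ commutes with $g_j$. By downward induction $g$ commutes with $g_0$. Finally, elements whose rotational parts differ by at most $1/4$ lie in the same coset, so the index is bounded by the compactness of $O(n)$.
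\end{proof}

Recall that $Z$ is the set of points that are moved at least $\epsilon_0$ by every parabolic element of $\Gamma$.

\begin{lemma}\label{cusps}
The set $Z$ is contractible and $Z/\Gamma$ is compact. An elliptic element of $\Gamma$ that fixes a parabolic fixed point has order at most $j_0$.
\end{lemma}
\begin{proof}
For a parabolic fixed point $\xi$, let $\phi_\xi(x)$ be the least displacement at $x$ of a parabolic element fixing $\xi$. This function is continuous, and it increases strictly from $0$ to $\infty$ along each geodesic running away from $\xi$. By Theorem \ref{known} the sets $\{\phi_\xi\leq\epsilon_0\}$ are disjoint, and they form a locally finite family as $\Gamma$ is discrete. Sliding each of them away from $\xi$ to the level $\phi_\xi=\epsilon_0$ retracts $X$ onto $Z$, so $Z$ is contractible. By Theorem \ref{known}(3) each set $\{\phi_\xi<\epsilon_0\}$ contains a horoball, and so $Z/\Gamma$ is compact.

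The stabiliser of $\xi$ acts cocompactly on a horosphere $H\cong\R^{n-1}$, so it is finitely generated. Its generators move points far enough towards $\xi$ by less than $\epsilon_0$, so it has a nilpotent subgroup $L$ of index at most $j_0$. The elements of finite order in $L$ form a finite normal subgroup $F$. The fixed set of $F$ is an $L$-invariant totally geodesic submanifold, of dimension $d$ say, with $\xi$ in its ideal boundary. It meets $H$ in a closed copy of $\R^{d-1}$. A torsion-free subgroup of finite index in $L$ acts freely and cocompactly on both $\R^{n-1}$ and $\R^{d-1}$, so $d=n$ by cohomological dimension. Therefore $F$ is trivial, and finite subgroups of the stabiliser have order at most $j_0$.
\end{proof}

\begin{definition}
Let $\epsilon=\min\{\epsilon_0/2,\,1/(4\kappa j_0)\}$. An element $g\in\Gamma$ is \emph{small at $x$} if $|g|_x\leq\epsilon$. If $g\neq1$ is elliptic or loxodromic, $\Min(g)$ denotes its fixed set or its axis.

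A subset $S\subset\Gamma$ \emph{has a logarithm} if there are a torsion-free abelian group $\Lambda$, a homomorphism $\exp:\Lambda\to\Gamma$ and a map $\lambda:S\to\Lambda$ such that $\exp\lambda(g)=g$ for all $g\in S$, and $\lambda(gg')=\lambda(g)+\lambda(g')$ whenever $g$, $g'$ and $gg'$ lie in $S$.
\end{definition}

\begin{lemma}\label{small}
If a non-trivial element that is not parabolic is small at $x$, then $x\in Z$. If $x\in Z$, then no small element at $x$ is parabolic and the set of small elements at $x$ has a logarithm. In this case there are at most $2^n+1$ different sets $\Min(g)$ with $g\neq1$ small at $x$, and each has codimension at least two.
\end{lemma}
\begin{proof}
A non-trivial orthogonal matrix of order $j$ has distance at least $4/j$ from $I$. So by Lemma \ref{bundle}(2), a non-trivial small elliptic element has order greater than $j_0$. By Lemma \ref{cusps} it fixes no parabolic fixed point. Neither does a loxodromic element, by Theorem \ref{known}(3). If $x\notin Z$, then all small elements at $x$ fix a parabolic fixed point, by parts (1) and (2) of Theorem \ref{known}. This proves the first claim.

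Let $x\in Z$. No small element is parabolic, as $\epsilon<\epsilon_0$. By the previous paragraph and Theorem \ref{known}, the small elements preserve a common point or geodesic $Y$. They satisfy $\|\rot(g)-I\|\leq1/4$, so by Lemma \ref{frobenius} they commute and translate $Y$ by signed distances $\ell(g)$. Put $\lambda(g)=(\ell(g),\log\rot(g))$, with the logarithm given by its power series. The matrices $\log\rot(g)$ commute and have norm less than $1/2$. As the exponential is injective on skew matrices of norm less than $1$, the map $\lambda$ is additive in the required sense. We take $\Lambda$ to be the group generated by its values and $\exp$ to be the exponential map.

If $\ell(g)\neq0$ then $\Min(g)=Y$. Otherwise $g$ fixes a chosen point $o\in Y$, and $\Min(g)=\exp_o\ker(\rot(g)-I)$. The commuting matrices $\rot(g)$ are simultaneously diagonalisable over $\mathbb{C}$, so at most $2^n$ kernels occur. Each has even codimension, since $-1$ is not an eigenvalue.
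\end{proof}

\begin{remark}\label{constants}
For the rest of the paper we put
$$\delta(x)=\min_{g\neq1}|g|_x,\qquad h(x)=\max\{0,\log(\epsilon/\delta(x))\},$$
and we call $h(x)$ the \emph{depth} of $x$. By Lemma \ref{bundle}(1) the depth is $\kappa$-Lipschitz. The orbit of a frame at $x$ is $\delta(x)$-separated and the fibres of $\hX$ have bounded diameter, so packing gives
\begin{equation}\label{nubound}
\nu(x)\leq Ce^{Ch(x)}.
\end{equation}
We let $\mathcal{Y}$ be the family of all sets $\Min(g)$, where $g\neq1$ is small at some point of $Z$. For $Y\in\mathcal{Y}$ we write $\Gamma_Y$ for its stabiliser in $\Gamma$, and $\Sigma_t(Y)$ for the set of points at distance $t$ from $Y$. We measure distances in $\Sigma_t(Y)/\Gamma_Y$ with the metric of $X/\Gamma_Y$.
\end{remark}

\subsection{Deep points and a lower bound on systole length}
The use of an invariant subspace in the following proof goes back to Gromov \cite{Gro78}.

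\begin{lemma}\label{crosssection}
There is a constant $b\in(0,1/5]$, depending only on $n$, such that for all $Y\in\mathcal{Y}$ and $t\geq1$ the space $\Sigma_t(Y)/\Gamma_Y$ is connected and has diameter greater than $2b$.
\end{lemma}
\begin{proof}
The set $\Sigma_t(Y)$ is connected because $Y$ has codimension at least two. The radial projections of $\Sigma_t(Y)$ onto $\Sigma_1(Y)$ and onto $Y$ are equivariant. They are nearest point projections to convex sets, so they are $1$-Lipschitz. It is therefore enough to bound the diameter of $Y/\Gamma_Y$ or of $\Sigma_1(Y)/\Gamma_Y$ from below.

Suppose that $\dim Y\geq2$ and that $Y/\Gamma_Y$ has diameter at most $\epsilon_0/4$. Then $\Gamma_Y$ is generated by elements that move a given point of $Y$ by at most $\epsilon_0$. By Theorem \ref{known} it preserves the distance to a point, the distance to a geodesic, or a Busemann function. Each of these functions is unbounded on $Y$, which is a contradiction.

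Now suppose that $\dim Y\leq1$. Let $A<\Gamma_Y$ be the abelian subgroup of Lemma \ref{frobenius}, and let $j$ be its index. The normal space of $Y$ has dimension at least $n-1\geq3$, and commuting orthogonal matrices have a common invariant line or plane. So the normal bundle of $Y$ is an orthogonal sum of non-zero parallel $A$-invariant subbundles $W$ and $W'$. Take unit vectors $u\in W$ at $o\in Y$ and $u'\in W'$ at $o'\in Y$. We claim that $d(\exp u,\exp u')\geq1/2$. If $d(o,o')\geq1/2$ this follows by projecting to $Y$. Otherwise let $u''$ be the parallel transport of $u'$ to $o$. The two curvature bounds give $d(\exp u,\exp u'')\geq\sqrt2$ and $d(\exp u',\exp u'')\leq\frac12\cosh 1<0.8$, and the claim follows.

So $\Sigma_1(Y)/A$ has diameter at least $1/2$. If $\Sigma_1(Y)/\Gamma_Y$ has diameter $D$, then the connected space $\Sigma_1(Y)/A$ is covered by $j$ closed balls of radius $D$. Hence $2jD\geq1/2$.
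\end{proof}

We can now count the deep points.

\begin{theorem}\label{mainsubthm}
Let $\mathcal{P}$ be a maximal $1$-separated subset of $Z/\Gamma$. For all $t\geq0$,
$$\#\{z\in\mathcal{P}:h(z)\geq t\}\leq Ce^{-ct}\vol(X/\Gamma).$$
\end{theorem}
\begin{proof}
The set $\mathcal{P}$ is finite by Lemma \ref{cusps}. Fix a bounded $T>2$ with $\cosh(a(T-1))\geq10/b$. For one $Y$ in each $\Gamma$-orbit in $\mathcal{Y}$ and each integer $i\geq1$, choose a maximal $4b$-separated subset $P_i(Y)$ of $\Sigma_{iT}(Y)/\Gamma_Y$. Extend this choice to all of $\mathcal{Y}$ by translation. For $t\geq0$ let
$$X_Y(t)=\{x\in X: |g|_x\leq\epsilon e^{-t}\text{ for some } g\neq1\text{ with }\Min(g)=Y\}.$$
This set is $\Gamma_Y$-invariant, and it lies in $Z$ by Lemma \ref{small}. By Lemma \ref{bundle}(1), the $D$-neighbourhood of $X_Y(t+\kappa D)$ lies in $X_Y(t)$. Let $F(t)$ be the number of points of $\bigcup_iP_i(Y)$ in $X_Y(t)/\Gamma_Y$, summed over one $Y$ from each orbit. Put $t_1=\kappa(T+1)$.

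\emph{Step (i)} We show that $F(t+t_1)\leq F(t)/2$. Let $x\in P_i(Y)$. By Lemma \ref{crosssection} there is a point $y\in\Sigma_{iT}(Y)/\Gamma_Y$ at distance exactly $b$ from $x$. Move $x$ and $y$ radially outwards by $T$, and choose points $x'$ and $y'$ of $P_{i+1}(Y)$ within $4b$ of the two results. By (\ref{jacobi}) and the choice of $T$, the radial projections of $x'$ and $y'$ to $\Sigma_{iT}(Y)/\Gamma_Y$ are within $b/10$ of $x$ and $y$ respectively. So $x'\neq y'$. Both projections are at distance less than $2b$ from $x$, so different points $x$ give disjoint pairs $\{x',y'\}$. Finally, $x'$ and $y'$ are within $T+5b\leq T+1$ of $x$. So they lie in $X_Y(t)/\Gamma_Y$ whenever $x$ lies in $X_Y(t+t_1)/\Gamma_Y$.

\emph{Step (ii)} We show that $F(\kappa)\leq C|\mathcal{P}|$. Fix a lift $\tilde z\in Z$ of each $z\in\mathcal{P}$. Let $(Y,x)$ be counted by $F(\kappa)$, with $x$ lifted to $X$. As $x\in Z$, we may translate the pair by $\Gamma$ so that $x$ is within $1$ of some $\tilde z$. Then $\tilde z\in X_Y(0)$, so by Lemma \ref{small} there are at most $2^n+1$ possibilities for $Y$ once $z$ is given. By packing, there are boundedly many possibilities for $x$ modulo $\Gamma_Y$ once $z$ and $Y$ are given.

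\emph{Step (iii)} We show that at most $CF(t)$ points of $\mathcal{P}$ have depth at least $t+t_1$. Such a point has a lift in $X_Y(t+t_1)$, where $Y=\Min(g)$ and $g$ realises $\delta$ at this lift. Moving away from $Y$ by at most $T$, we reach $\Sigma_{iT}(Y)$ for some $i\geq1$. So the point is within $T+1$ of the image in $X/\Gamma$ of a point counted by $F(t)$. By packing, each such image is within $T+1$ of boundedly many points of $\mathcal{P}$.

The three steps together give $\#\{z\in\mathcal{P}:h(z)\geq t\}\leq Ce^{-ct}|\mathcal{P}|$. In particular at least half of the points of $\mathcal{P}$ have bounded depth, and so have bounded $\nu$ by (\ref{nubound}). The open ball of radius $1/2$ about $\tilde z$ has volume at least $c$ and maps at most $\nu(\tilde z)$ to one into $X/\Gamma$. The images of these balls are disjoint. Hence $|\mathcal{P}|\leq C\vol(X/\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm4}]
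Take $k=0$. Every $1$-separated set lies in a maximal one, so the first claim follows from Theorem \ref{mainsubthm} and (\ref{nubound}). As the depth is Lipschitz, the same theorem gives $\delta\geq c(1+V)^{-C}$ on $Z$. By Lemma \ref{small}, the bound $|g|_x\geq c(1+V)^{-C}$ then holds for all $x\in X$ and all non-trivial $g$ that are not parabolic.

Among any $J+1$ elements of $O(n)$, two are within $CJ^{-1/n^2}$ of each other. If $g$ is elliptic of order $J+1$ and fixes $x$, Lemma \ref{bundle}(2) gives a non-trivial power with $|g^j|_x\leq CJ^{-1/n^2}$. If $g$ is loxodromic with translation length $\ell\leq1$, we take $x$ on its axis and $J=\lfloor\ell^{-1/2}\rfloor$. This gives a non-trivial power with $|g^j|_x\leq\ell^{1/2}+CJ^{-1/n^2}$. Comparing with the lower bound completes the proof.
\end{proof}

\subsection{Orbifolds without pinching}
The metrics below are obtained by closing up the warped product ends of Fujiwara \cite{Fuj88} with a small cone angle.

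\begin{proof}[Proof of Theorem \ref{mainthm3}]
Gromov and Thurston \cite{GT87} constructed a closed oriented hyperbolic $n$-manifold $M$ with a totally geodesic submanifold $\Sigma$ of codimension two that bounds an oriented hypersurface. On a tube of some radius $r_0$ about $\Sigma$, the metric is locally
$$dr^2+f_1(r)^2\,d\theta^2+f_2(r)^2\,g_\Sigma$$
with $f_1=\sinh$ and $f_2=\cosh$. For any positive functions $f_1$ and $f_2$, the sectional curvatures of such a metric are convex combinations of
\begin{equation}\label{curvatures}
-\frac{f_1''}{f_1},\qquad-\frac{f_2''}{f_2},\qquad-\frac{f_1'f_2'}{f_1f_2},\qquad-\frac{1+(f_2')^2}{f_2^2}.
\end{equation}
Choose smooth functions $F_1$ and $F_2$ on $(-\infty,r_0]$ that are positive and have positive first and second derivatives. We ask that they agree with $\sinh$ and $\cosh$ near $r_0$, and that $F_1=\alpha e^r$ and $F_2=\beta+\gamma e^r$ for $r\leq-1$, with $\alpha,\beta,\gamma>0$. They are found by choosing increasing derivatives with suitable integrals. Let $\chi$ be a smooth function equal to $1$ for $r\leq-2$ and to $0$ for $r\geq-1$. For large $m$, define $L$ by $2\alpha e^{-L}=1/m$, and on $[-L,r_0]$ put
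$$f_1=F_1-\alpha\chi e^{-2L-r},\qquad f_2=F_2+\gamma\chi e^{-2L-r}.$$
For $r\leq-2$ we have $f_1=\frac1m\sinh(r+L)$ and $f_2=\beta+2\gamma e^{-L}\cosh(r+L)$. Replacing the tube by this metric therefore gives a smooth Riemannian orbifold with underlying space $M$ and cone angle $2\pi/m$ along $\Sigma$.

For $r\leq-2$ these formulas show that the quantities (\ref{curvatures}) are negative and bounded independently of $m$. The same holds on $[-2,r_0]$ for large $m$, as $f_i$ converges to $F_i$ there in the $C^2$ norm. The volume is bounded independently of $m$, since $f_1\leq F_1$ and $f_2$ is uniformly bounded. After one rescaling, all the curvatures lie in $[-1,0)$. A closed orbifold of non-positive curvature is developable (see Chapter III.$\mathcal{G}$ of \cite{BH99}), so our orbifold has the form $X_m/\Gamma_m$.

The group $\Gamma_m$ is the quotient of $\pi_1(M\setminus\Sigma)$ by the $m$-th powers of the meridians. Intersection with the hypersurface gives a homomorphism $\Gamma_m\to\Z/m$ that takes a meridian to a generator. So a meridian has order exactly $m$ in $H_1(\Gamma_m;\Z)$.
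\end{proof}

\section{Bound on torsion homology}
In this section we combine the count of deep points with a chain complex built from local pieces to prove Theorem \ref{mainthm1}. The idea of replacing the pieces of a classifying space by small complexes while controlling the norms of the boundary maps also appears in the work of Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG}. Here the pieces come from local relations among small elements rather than from subgroups of $\Gamma$. We work in the following setting.

\begin{definition}\label{admissible}
Let a group $\Gamma$ act freely, properly discontinuously and cocompactly by isometries on a metric space $W$. The action is \emph{$(k,D,r)$-admissible} if the following hold.
\begin{enumerate}
\item The reduced singular homology of $W$ vanishes in degrees at most $k+1$.
\item For $0<s\leq r$, an $s$-separated subset of a closed ball of radius $3s$ has at most $D$ points.
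\item For each $o\in W$, the set $\{g\in\Gamma:d(o,go)\leq9r\}$ has a logarithm.
\end{enumerate}
We then fix a maximal $r$-separated subset $\V$ of $W/\Gamma$, with preimage $\widetilde\V\subset W$. The \emph{weight} of a point $v\in\V$ with lift $o$ is
$$w(v)=2+\max\Big\{0,\ \log\frac{r}{\min_{g\neq1}d(o,go)}\Big\}.$$
\end{definition}

Until the end of the proof of Lemma \ref{mainlem1} we fix such an action, and constants depend only on $k$ and $D$. Let $B$ be the simplicial complex whose simplexes are the non-empty subsets of $\V$ of diameter at most $3r$. By (2), each vertex lies in boundedly many simplexes. For $\sigma\in B$ let $w(\sigma)$ be the largest weight of a vertex of $\sigma$.

\begin{definition}
Let $\G$ be the groupoid with object set $\V$ whose arrows are the $\Gamma$-orbits of ordered pairs of points of $\widetilde\V$. It is connected and its vertex groups are isomorphic to $\Gamma$.

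For $\sigma\in B$ we define a groupoid $\G_\sigma$ with object set $\sigma$. It has a generating arrow $[x,y]$ for each $\Gamma$-orbit of pairs of lifts $x,y$ of vertices of $\sigma$ with $d(x,y)\leq3r$. We impose the \emph{triangle relations} $[x,y][y,z]=[x,z]$ whenever all three arrows are defined. We then replace the vertex groups by their largest torsion-free abelian quotients. An inclusion $\sigma'\subset\sigma$ induces a functor $\G_{\sigma'}\to\G_\sigma$, and these functors are compatible with composition.

Choose a lift $o$ of one vertex of $\sigma$, and lifts $o_v$ of all the vertices $v$ within $3r$ of $o$, with $o$ among them. Let $A_\sigma$ be the vertex group at the image of $o$, written additively. The \emph{coordinate} of an arrow $f$ from $u$ to $v$ is the element $[o,o_u]f[o_v,o]$ of $A_\sigma$. We write $\langle x,y\rangle$ for the coordinate of $[x,y]$.
\end{definition}

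So $A_\sigma$ is the largest torsion-free quotient of the abelian group generated by the symbols $\langle x,y\rangle$, subject to the triangle relations and the relations $\langle o,o_v\rangle=0$. An arrow is determined by its ends and its coordinate.

\begin{lemma}\label{functor}
Sending $[x,y]$ to the orbit of $(x,y)$ defines functors $\G_\sigma\to\G$ that are compatible with inclusions of simplexes.
\end{lemma}
\begin{proof}
The triangle relations hold in $\G$. It remains to check that the resulting homomorphism from the vertex group to $\Gamma$ factors through a torsion-free abelian group. Every generator has the form $[o_u,go_v]$ with $d(o,go)\leq9r$, and its coordinate is sent to $g$. Let $\lambda$ be the logarithm given by Definition \ref{admissible}(3). The assignment $\langle o_u,go_v\rangle\mapsto\lambda(g)$ respects the triangle relations and the relations $\langle o,o_v\rangle=0$. So the homomorphism factors through $\exp:\Lambda\to\Gamma$. Compatibility is clear on generators.
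\end{proof}

The group $A_\sigma$ may have exponentially many generators in terms of the weight. We next show that it has coordinates with only polynomially many digits. We use the maximum norm $|\cdot|$ on $\Z^d$.

\begin{lemma}\label{heights}
Let $w=w(\sigma)$. The group $A_\sigma$ is free abelian of rank $d\leq Cw$. It has a basis in which every $\langle x,y\rangle$ has norm at most $2^{Cw^3}$, and each vector of this basis is a combination of $d$ of the elements $\langle x,y\rangle$ with rational coefficients in $[0,1]$.
\end{lemma}
\begin{proof}
For $u,v\in\sigma$, choose a maximal $r$-separated set $F_{uv}$ among the lifts of $v$ within $3r$ of $o_u$. For $j\geq0$, choose a maximal $2^{-j-1}r$-separated set $F_v^j$ among the lifts of $v$ within $2^{-j}r$ of $o_v$. Each of these sets has at most $D$ points.

Given a symbol $\langle o_u,y\rangle$ with $y$ a lift of $v$, choose $y'\in F_{uv}$ within $r$ of $y$. Then $\langle o_u,y\rangle=\langle o_u,y'\rangle+\langle y',y\rangle$. The last symbol equals $\langle o_v,y''\rangle$ for a lift $y''$ of $v$ within $r$ of $o_v$. We repeat this step with $F_v^0,F_v^1,\dots$, halving the distance each time. After at most $Cw$ steps the distance is less than the distance between any two lifts of $v$, so the remainder is $\langle o_v,o_v\rangle=0$.

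Hence for some $m\leq Cw$ there is a set $E$ of at most $m$ symbols such that, by the triangle relations, every symbol is a sum of at most $m$ elements of $E$. Substituting these sums in the defining relations, we see that $A_\sigma$ is the largest torsion-free quotient of $\Z^E$ modulo a set of vectors of $\ell^1$-norm at most $3m$. In particular it is free abelian of rank $d\leq m$.

By Cramer's rule and Hadamard's inequality, there are $d$ independent integer vectors orthogonal to all these relations, with entries of absolute value at most $(3m)^m$. They define an injective homomorphism $\theta:A_\sigma\to\Z^d$ with $|\theta\langle x,y\rangle|\leq H$, where $H=m(3m)^m$. Choose independent elements $e_1,\dots,e_d$ among the $\langle x,y\rangle$. By the Hermite normal form, $A_\sigma$ has a basis $b_1,\dots,b_d$ in which each $b_i$ is a combination of the $e_j$ with coefficients in $[0,1]$. Then $|\theta b_i|\leq dH$, and $\det(\theta b_1,\dots,\theta b_d)$ is a non-zero integer. By Cramer's rule again, $\langle x,y\rangle$ has norm at most $d!(dH)^d\leq2^{Cw^3}$ in this basis.
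\end{proof}

\begin{definition}
Let $C_*(\sigma)$ be the unnormalised chain complex of the nerve of $\G_\sigma$. Using the basis of Lemma \ref{heights}, a $q$-simplex of this nerve is a sequence $((v_0,a_0),\dots,(v_q,a_q))$ in $\sigma\times\Z^d$, up to translation by $\Z^d$. Its \emph{diameter} is $\max|a_i-a_j|$. For $L\geq2$, a chain has \emph{size} at most $L$ if its $\ell^1$-norm and the diameters of its simplexes are all at most $L$.

Let $D_*(\sigma)$ be the cellular chain complex of the torus $\R^d/\Z^d$ with its product cell structure. It has rank $\binom dq$ in degree $q$ and zero differential. A chain in it has size at most $L$ if its $\ell^1$-norm is at most $L$. A linear map between such complexes is \emph{$\mu$-tame} if, in degrees at most $k+1$ and for all $L\geq 2$, it takes chains of size at most $L$ to chains of size at most $L^\mu$.
\end{definition}

The composite of a $\mu$-tame map and a $\mu'$-tame map is $\mu\mu'$-tame, within this range of degrees.

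\begin{lemma}\label{tame}
Let $w=w(\sigma)$. For $\sigma'\subset\sigma$, the induced map $C_*(\sigma')\to C_*(\sigma)$ is $Cw^3$-tame. There are also $Cw^3$-tame chain maps $\alpha:C_*(\sigma)\to D_*(\sigma)$ and $\beta:D_*(\sigma)\to C_*(\sigma)$, and a $Cw^3$-tame map $\eta:C_*(\sigma)\to C_{*+1}(\sigma)$, such that $\alpha\beta=1$ and $\beta\alpha=1+\del\eta+\eta\del$.
\end{lemma}
\begin{proof}
Let $\phi:A_{\sigma'}\to A_\sigma$ send a loop of $\G_{\sigma'}$ to the coordinate of its image. It takes the coordinate of a generator to a sum of three coordinates of generators. By Lemma \ref{heights}, applied to both $\sigma'$ and $\sigma$, the matrix of $\phi$ has entries at most $2^{Cw^3}$. An arrow of $\G_{\sigma'}$ with coordinate $e$ is a composite of a generator, the loop $e$ and another generator. So its image has a coordinate of norm at most $2^{Cw^3}(1+|e|)$. This proves the first claim.

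For the second, let $\widetilde C$ be the chain complex of all finite sequences in $\sigma\times\Z^d$, and let $\widetilde D$ be the cellular chain complex of the unit cubulation of $\R^d$. Both are free resolutions of $\Z$ over the group ring of $\Z^d$, with coinvariants $C_*(\sigma)$ and $D_*(\sigma)$. In $\widetilde C$, a reduced cycle bounds its cone from any vertex, and the cone has the same norm. In $\widetilde D$, a reduced cycle $z$ in a box with sides at most $L$ bounds a chain in that box of norm at most $dL\|z\|$. To see this, sweep $z$ onto a face of the box along each coordinate direction in turn.

We define equivariant maps by induction on the degree, one orbit of cells at a time. Let $\alpha(v,a)=a$. For a simplex $s$ of positive degree, let $\alpha s$ be the above filling of $\alpha\del s$ inside the smallest box that contains the $\Z^d$-coordinates of $s$. Fix $v_0\in\sigma$ and let $\beta(a)=(v_0,a)$. For a cube $e$ of positive dimension, let $\beta e$ be the cone over $\beta\del e$ from the image of a vertex of $e$. Finally let $\eta s$ be the cone over $\beta\alpha s-s-\eta\del s$ from the first vertex of $s$.

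If $s$ has degree $q\leq k+1$ and diameter at most $L$, then $\alpha s$ and $\eta s$ are supported over the box of $s$ and have norm at most $C(1+dL)^q$. The chain $\beta e$ has bounded norm and its simplexes have diameter at most $1$. As $d\leq Cw$, the induced maps on coinvariants are $Cw^3$-tame. They are inverse on homology and $D_*(\sigma)$ has zero differential, so $\alpha\beta=1$.
\end{proof}

We shall assemble these local complexes with the homological perturbation lemma, in the following form.

\begin{lemma}[See \cite{Cra04}]\label{perturbation}
Let $\alpha:(K,\del)\to(K',0)$ and $\beta:(K',0)\to(K,\del)$ be chain maps with $\alpha\beta=1$ and $\beta\alpha=1+\del\eta+\eta\del$. Let $\del'$ be a map of degree $-1$ on $K$ such that $(\del+\del')^2=0$ and $\eta\del'$ is nilpotent. Then $\sum_{j\geq0}\alpha\del'(\eta\del')^j\beta$ is a differential on $K'$, and the resulting complex has the same homology as $(K,\del+\del')$.
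\end{lemma}

\begin{lemma}\label{mainlem1}
For a $(k,D,r)$-admissible action, both $\log|\tors H_k(\Gamma;\Z)|$ and the least number of generators of $H_k(\Gamma;\Z)$ are at most
$$C\sum_{v\in\V}w(v)^C,$$
where $C$ depends only on $k$ and $D$.
\end{lemma}
\begin{proof}
Given a functor $M$ from the face poset of $B$ to chain complexes, let $K(M)$ be the total complex of the double complex
$$K_{p,q}(M)=\bigoplus_{\sigma_0\subsetneq\dots\subsetneq\sigma_p}M_q(\sigma_0).$$
Its differential is $\del+\del'$, where $\del$ is $(-1)^p$ times the differential of $M$ and $\del'$ is the alternating sum of the maps that omit one $\sigma_i$. Omitting $\sigma_0$ involves the map $M(\sigma_0)\to M(\sigma_1)$. Let $K=K(C_*)$.

\emph{Step (i)} We show that $H_k(\Gamma;\Z)$ is a direct summand of $H_k(K)$. Let $\widetilde S$ be the complex of singular simplexes of $W$ that lie in an open ball of radius $r/2$. It is a complex of free $\Z\Gamma$-modules and it has the same homology as $W$. Let $S$ be its complex of coinvariants. Choose equivariantly, for each point of $W$, a point of $\widetilde\V$ within $r$ of it. The vertices of a simplex $s$ of $\widetilde S$ then give a sequence $(x_0,\dots,x_q)$ in $\widetilde\V$ of diameter at most $3r$. This defines a chain map from $S$ to the chain complex of the nerve of $\G$. By Definition \ref{admissible}(1) and the comparison theorem for free resolutions, it induces an isomorphism $H_k(S)\to H_k(\Gamma;\Z)$.

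The points $x_i$ project to the vertex set of a simplex $c(s)$ of $B$. Let $S(\sigma)\subset S$ be spanned by those $s$ with $c(s)\subset\sigma$. Consider the map $K(S(\cdot))\to S$ that is given by the inclusions for $p=0$ and vanishes for $p>0$. For fixed $q$, the complex $K_{*,q}(S(\cdot))$ is a direct sum over the $q$-simplexes $s$ of the chain complexes of the posets $\{\sigma:\sigma\supset c(s)\}$. These posets have least elements, so the map is an isomorphism on homology.

Sending $s$ to the sequence of arrows $[x_0,x_1],\dots,[x_{q-1},x_q]$ defines chain maps $S(\sigma)\to C_*(\sigma)$, by the triangle relations. They are natural in $\sigma$. Together with Lemma \ref{functor}, they factor the isomorphism
$$H_k(K(S(\cdot)))\to H_k(S)\to H_k(\Gamma;\Z)$$
through $H_k(K)$.

\emph{Step (ii)} We replace $K$ by a small complex. Apply Lemma \ref{tame} to each summand of $K$, multiplying $\eta$ by $(-1)^p$. The map $\eta\del'$ lowers $p$, so Lemma \ref{perturbation} applies. It shows that $K$ has the same homology as a complex $K'$ whose underlying group is $\bigoplus D_*(\sigma_0)$, summed over all chains $\sigma_0\subsetneq\dots\subsetneq\sigma_p$ with a shift of degree by $p$.

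Fix such a chain and let $w=w(\sigma_p)$. It contributes at most $Cw^{k+1}$ basis elements of degree $k$ or $k+1$. The differential of a basis element of degree $k+1$ is a sum of boundedly many terms. Each term is a composite of boundedly many maps from Lemma \ref{tame} and identity maps, all for faces of $\sigma_p$ and in degrees at most $k+1$. So this differential has $\ell^1$-norm at most $2^{Cw^C}$.

\emph{Step (iii)} We use the estimate of Gabber and Soul\'e \cite{Sou99}. The torsion subgroup of $H_k(K')$ is that of the cokernel of $K'_{k+1}\to K'_k$. Its order is the greatest common divisor of the minors of this map whose size equals its rank. By Hadamard's inequality, the order is at most the product of the norms of the non-zero columns. Each simplex of $B$ is the top of boundedly many chains, and each vertex lies in boundedly many simplexes. So Step (ii) gives
$$\log|\tors H_k(K')|\leq C\sum_{v\in\V}w(v)^C.$$
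The rank of $K'_k$, and hence the number of generators of $H_k(K')$, satisfies the same bound. By Step (i), both bounds pass to $H_k(\Gamma;\Z)$.
\end{proof}

The main results now follow by applying this lemma to the frame bundle.

\begin{proof}[Proof of Theorem \ref{mainthm1}]
Let $W$ be the part of $\hX$ that lies over $Z$, with the restricted metric, and let $r=\epsilon/9$. By Lemma \ref{cusps}, the quotient $W/\Gamma$ is compact and $W$ is a bundle over a contractible base. Its fibre is $(k+1)$-connected, so condition (1) of Definition \ref{admissible} holds. Condition (2) holds with bounded $D$ by packing, and condition (3) holds by Lemma \ref{small}.

Let $\mathcal{P}$ be as in Theorem \ref{mainsubthm}. Each $v\in\V$ lies over a point within distance $1$ of some $z\in\mathcal{P}$, and then $w(v)\leq2+\kappa+h(z)$. By packing, boundedly many $v$ are assigned to each $z$. So for every exponent $q$, Theorem \ref{mainsubthm} gives
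$$\sum_{v\in\V}w(v)^q\leq C\sum_{t=0}^\infty(3+\kappa+t)^qe^{-ct}\vol(X/\Gamma).$$
The series converges, and the theorem follows from Lemma \ref{mainlem1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Let $U$ be a maximal compact subgroup of $G$. The symmetric space $X=G/U$ has dimension at least four, and after scaling its curvature lies in $[-1,-1/4]$. The image $\bar\Gamma$ of $\Gamma$ in the isometry group of $X$ is a lattice, and $\vol(X/\bar\Gamma)$ is comparable to $\vol(G/\Gamma)$. If $G$ has trivial centre, Theorem \ref{mainthm1} applies directly.

In general, embed $U$ in some $O(l)$ and let $\Omega$ be the Stiefel manifold of $l$-frames in $\R^{l+k+2}$. Give $X'=G\times_U\Omega$ a Riemannian metric that is invariant under the transitive action of $G\times O(l+k+2)$. Let $W$ be the part of $X'$ over the set $Z$ defined by $\bar\Gamma$. Conditions (1) and (2) of Definition \ref{admissible} hold as before.

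The group $G$ acts freely and properly on $X'$. So $g$ moves a point over $xU$ by a small amount exactly when $x^{-1}gx$ is close to the identity, and the displacement is then comparable to the distance from $x^{-1}gx$ to the identity. The same is true for the action of the adjoint group on $\hX$, and the two groups are locally isomorphic. Hence there is $r>0$, depending only on $G$ and $k$, such that the elements of $\Gamma$ that move a point of $W$ by at most $9r$ map injectively to small elements of $\bar\Gamma$, with comparable displacements. Their images commute by Lemma \ref{small}. Two elements close to the identity of a Lie group commute only if their logarithms in the Lie algebra do. So for small enough $r$ the logarithm of $G$ gives condition (3). The weights are at most a constant plus the depth for $\bar\Gamma$, and we conclude as in the proof of Theorem \ref{mainthm1}.
\end{proof}

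\begin{thebibliography}{BGS85}

\bibitem[ABFG]{ABFG}
M.~Ab\'ert, N.~Bergeron, M.~Fr\k{a}czyk, and D.~Gaboriau.
\newblock On homology torsion growth.
\newblock arXiv:2106.13051.

\bibitem[BGS20]{BGS20}
U.~Bader, T.~Gelander, and R.~Sauer.
\newblock Homology and homotopy complexity in negative curvature.
\newblock {\em J. Eur. Math. Soc.}, 22:2537--2571, 2020. arXiv:1612.04871.

\bibitem[BGS85]{BGS85}
W.~Ballmann, M.~Gromov, and V.~Schroeder.
\newblock {\em Manifolds of nonpositive curvature}.
\newblock Birkh\"auser, Boston, 1985.

\bibitem[BH99]{BH99}
M.~R. Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer, Berlin, 1999.

\bibitem[Bow95]{Bow95}
B.~H. Bowditch.
\newblock Geometrical finiteness with variable negative curvature.
\newblock {\em Duke Math. J.}, 77:229--274, 1995.

\bibitem[BS87]{BS87}
M.~Burger and V.~Schroeder.
\newblock Volume, diameter and the first eigenvalue of locally symmetric spaces of rank one.
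\newblock {\em J. Differential Geom.}, 26:273--284, 1987.

\bibitem[CFG92]{CFG92}
J.~Cheeger, K.~Fukaya, and M.~Gromov.
\newblock Nilpotent structures and invariant metrics on collapsed manifolds.
\newblock {\em J. Amer. Math. Soc.}, 5:327--372, 1992.

\bibitem[Cra04]{Cra04}
M.~Crainic.
\newblock On the perturbation lemma, and deformations.
\newblock arXiv:math/0403266.

\bibitem[FHR]{FHR}
M.~Fr\k{a}czyk, S.~Hurtado, and J.~Raimbault.
\newblock Topological complexity of arithmetic locally symmetric spaces.
\newblock {\em Invent. Math.}

\bibitem[Fuj88]{Fuj88}
K.~Fujiwara.
\newblock A construction of negatively curved manifolds.
\newblock {\em Proc. Japan Acad. Ser. A}, 64:352--355, 1988.

\bibitem[Gel04]{Gel04}
T.~Gelander.
\newblock Homotopy type and volume of locally symmetric manifolds.
\newblock {\em Duke Math. J.}, 124:459--515, 2004.

\bibitem[Gel11]{Gel11}
T.~Gelander.
\newblock Volume versus rank of lattices.
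\newblock {\em J. Reine Angew. Math.}, 661:237--248, 2011.

\bibitem[GR70]{GR70}
H.~Garland and M.~S. Raghunathan.
\newblock Fundamental domains for lattices in ({$\R$}-)rank 1 semisimple Lie groups.
\newblock {\em Ann. of Math. (2)}, 92:279--326, 1970.

\bibitem[Gro78]{Gro78}
M.~Gromov.
\newblock Manifolds of negative curvature.
\newblock {\em J. Differential Geom.}, 13:223--230, 1978.

\bibitem[GT87]{GT87}
M.~Gromov and W.~Thurston.
\newblock Pinching constants for hyperbolic manifolds.
\newblock {\em Invent. Math.}, 89:1--12, 1987.

\bibitem[KR20]{KR}
T.~Kalelkar and S.~Raghunath.
\newblock Bounds on Pachner moves and systoles of cusped 3-manifolds.
\newblock arXiv:2007.02781.

\bibitem[Qui71]{Qui71}
D.~Quillen.
\newblock The spectrum of an equivariant cohomology ring, I, II.
\newblock {\em Ann. of Math. (2)}, 94:549--602, 1971.

\bibitem[Rez95]{Rez95}
A.~Reznikov.
\newblock The volume and the injectivity radius of a hyperbolic manifold.
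\newblock {\em Topology}, 34:477--479, 1995.

\bibitem[Sam13]{Sam13}
I.~Samet.
\newblock Betti numbers of finite volume orbifolds.
\newblock {\em Geom. Topol.}, 17:1113--1147, 2013.

\bibitem[Sen]{Sen}
H.~Senska.
\newblock Homology bounds for hyperbolic orbifolds.
\newblock Preprint.

\bibitem[Sou99]{Sou99}
C.~Soul\'e.
\newblock Perfect forms and the Vandiver conjecture.
\newblock {\em J. Reine Angew. Math.}, 517:209--221, 1999.

\end{thebibliography}

\end{document}
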